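\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\chang{\twoheadrightarrow}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\trh{\textsf{\textup{TH}}}
\newcommand\acg{\mathrm{CG}^{\cup}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pcf}{pcf}
\DeclareMathOperator{\hull}{hull}
\setlist[enumerate,1]{label={(\roman*)}}

\title[Club guessing and Chang's conjecture]{Club guessing, Chang's conjecture,\\ and the bound on $2^{\aleph_\omega}$}
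\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Shelah used club guessing to prove that if $\aleph_\omega$ is a strong limit, then $2^{\aleph_\omega}<\aleph_{\omega_4}$. We prove that Chang's conjecture lowers this bound to $\aleph_{\omega_3}$, and that so does the existence of a saturated ideal on $\aleph_1$.

This follows from a dichotomy in $\zfc$: for every infinite cardinal $\theta$, either there are $\theta^{++}$ many eventually different functions from $\theta^+$ to $\theta$, or $|\pcf(a)|\le\theta^{++}$ for every progressive interval $a$ of size $\theta$. The main ingredient is a new form of club guessing at the critical cofinality. It also shows that, under Chang's conjecture, almost all points of cofinality $\aleph_3$ in a scale are good.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
This paper is about the number four in Shelah's bound on the power of $\aleph_\omega$, and about the club-guessing theorem responsible for it. We first recall the background. Notation is collected in Subsection~\ref{notation}.

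At singular cardinals of uncountable cofinality, the effect of Chang's conjecture on cardinal arithmetic has been known since the 1970s.

\begin{fact}\label{magidor} Suppose that $\aleph_{\omega_1}$ is a strong limit.
\begin{enumerate}[(1)]
\item \textup{(Galvin and Hajnal \cite{GH})} $2^{\aleph_{\omega_1}}<\aleph_{(2^{\aleph_1})^+}$.
\item \textup{(Magidor \cite{Ma})} If Chang's conjecture holds, then $2^{\aleph_{\omega_1}}<\aleph_{\omega_2}$.
\end{enumerate}
\end{fact}

The proofs rely on ranks of functions modulo a countably complete ideal, and they do not apply to countable cofinality. There, the bounds come from Shelah's pcf theory.

\begin{fact}[Shelah {\cite[Chapter~IX]{Sh}}]\label{four} For every infinite progressive interval $a$ of regular cardinals, $|\pcf(a)|\le\min\{2^{|a|},|a|^{+3}\}$. Consequently, if $\aleph_\omega$ is a strong limit, then
$$2^{\aleph_\omega}<\min\{\aleph_{(2^{\aleph_0})^+},\aleph_{\omega_4}\}.$$
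\end{fact}

Expositions may be found in \cite{AM,Je}, and a recent self-contained proof in \cite{Go}. Whether the four can be lowered is a long-standing problem. Jech and Shelah \cite{JS} began the study of how far abstract properties of the pcf operator can take us. Er-rhaimini and Veli\v{c}kovi\'c \cite{EV} showed that structures with these properties consistently exist in every height below $\omega_3$. This makes $\aleph_{\omega_3}$ the natural target.

The four comes from the following theorem.

\begin{fact}[Shelah {\cite[Chapter~III]{Sh}}]\label{classical} Suppose that $\lambda,\kappa$ are infinite regular cardinals with $\lambda^+<\kappa$. One may choose, for each $\delta\in E^\kappa_\lambda$, a club $C_\delta$ in $\delta$ of ordertype $\lambda$, in such a way that every club in $\kappa$ includes one of the sets $C_\delta$.
\end{fact}

The proof of Fact~\ref{four} ends with the observation that an increasing $\omega_1$-sequence of subsets of a countable set stabilizes. It therefore needs guesses of ordertype $\omega_1$. Fact~\ref{classical} supplies these for clubs in $\omega_3$, and a sequence of length $\omega_3$ is bounded in $\omega_4$.

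To save a cardinal, one has to guess clubs of $\omega_2$ at points of cofinality $\omega_1$, which is the \emph{critical cofinality} $\kappa=\lambda^+$ left out by Fact~\ref{classical}. Some guessing is available there. The following instance of a theorem of Inamdar and Rinot unifies two results of Shelah.

\begin{fact}[{\cite[\S1.2]{IR}}] One may choose, for each $\delta\in E^{\omega_2}_{\omega_1}$, a club $C_\delta$ in $\delta$ of ordertype $\omega_1$, so that for every club $D\s\omega_2$ there is a $\delta$ with
$\min(C_\delta\setminus(\beta+1))\in D\cap E^{\omega_2}_{\omega_1}$ for stationarily many $\beta<\delta$.
\end{fact}

Here, many points of the guess belong to $D$, but we are not told which. The pcf argument needs a set that is named in advance and lies entirely inside $D$. A list of $\aleph_2$ many uncountable sets with this feature exists if $2^{\aleph_1}=\aleph_2$, but by the next result it need not exist in general.

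\begin{fact}[Abraham and Shelah \cite{AS}] It is consistent that there are $\aleph_3$ many clubs in $\omega_2$, any $\aleph_2$ of which have a countable intersection.
\end{fact}

Our approach is to use countable guesses. We ask that the guess lie inside the given club and that it also witness the stabilization for which an uncountable guess was wanted. We shall show that if this kind of guessing fails, then so does Chang's conjecture.

The same four occurs in the theory of scales.

\begin{fact}[Sharon and Viale \cite{SV}, building on \cite{Sh}]\label{svfact} For every scale of length $\aleph_{\omega+1}$ on $\aleph_\omega$, there is a club in $\aleph_{\omega+1}$ all of whose points of cofinality at least $\aleph_4$ are good. Consequently, $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_{n+1},\aleph_n)$ fails whenever $3\le n<\omega$.
\end{fact}

In \cite{SV}, smaller cofinalities are treated using simultaneous reflection of stationary sets. Our guessing principle handles cofinality $\aleph_3$ without a reflection hypothesis.

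\subsection{The results}
In what follows, $\theta$ is an infinite cardinal, $\lambda$ is a regular cardinal above $\theta$, and $S$ is a stationary subset of $E^{\lambda^+}_\lambda$.

Our first result is a counterpart of Fact~\ref{magidor}(2) for countable cofinality.

\begin{mainthm}\label{A} Suppose that Chang's conjecture holds, or that there is a saturated ideal on $\aleph_1$. Then:
\begin{enumerate}[(1)]
\item $\cf([\aleph_\omega]^{\aleph_0},{\s})<\aleph_{\omega_3}$. In particular, if $\aleph_\omega$ is a strong limit, then
$$2^{\aleph_\omega}<\aleph_{\omega_3}.$$
\item For every $\delta<\omega_3$ of cofinality $\omega$, if $\aleph_\delta$ is a strong limit, then $2^{\aleph_\delta}<\aleph_{\omega_3}$.
\end{enumerate}
\end{mainthm}

Chang's conjecture is preserved by ccc forcing, so it puts no bound on $2^{\aleph_0}$ or $2^{\aleph_1}$. As far as we know, neither hypothesis of Theorem~\ref{A} was previously known to improve Shelah's bound. When $|\delta|=\aleph_2$, Clause~(2) gives the bound $\aleph_{|\delta|^+}$ predicted by the pcf conjecture for intervals.

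The hypotheses are used only to refute a classical combinatorial principle.

\begin{defn} The \emph{transversal hypothesis} $\trh(\lambda,\theta)$ asserts that there is a sequence $\langle f_\alpha\mid\alpha<\lambda^+\rangle$ of functions from $\lambda$ to $\theta$ such that, for all $\alpha<\beta<\lambda^+$, the set $\{j<\lambda\mid f_\alpha(j)=f_\beta(j)\}$ is bounded in $\lambda$.
\end{defn}

\begin{mainthm}\label{B} For every infinite cardinal $\theta$, either $\trh(\theta^+,\theta)$ holds, or both of the following do:
\begin{enumerate}[(1)]
\item $|\pcf(a)|\le\theta^{++}$ for every progressive interval $a$ of regular cardinals with $|a|=\theta$;
\item for every $\delta<\theta^{+3}$ of cofinality $\theta$, if $\aleph_\delta$ is a singular strong limit, then $2^{\aleph_\delta}<\aleph_{\theta^{+3}}$.
\end{enumerate}
\end{mainthm}

Behind this is a club-guessing theorem at the critical cofinality.

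\begin{mainthm}\label{C} Suppose that $\trh(\lambda,\theta)$ fails. Then there is a matrix $\langle A_{\delta,i}\mid\delta\in S,\ i<\lambda\rangle$ with $A_{\delta,i}\in[\delta]^{<\lambda}$ that has the following property. For every club $D\s\lambda^+$ and every sequence $\langle V_\alpha\mid\alpha<\lambda^+\rangle$ of subsets of $\theta$, there are $\delta\in S$ and $i<\lambda$ such that
$$A_{\delta,i}\s D\quad\text{and}\quad V_\delta\s\bigcup\{V_\alpha\mid\alpha\in A_{\delta,i}\}.$$
\end{mainthm}

Our last result lowers the threshold in Fact~\ref{svfact}. Its third clause bears on the problem of collapsing successors of singulars, studied by Cummings \cite{Cu}.

\begin{mainthm}\label{D} Suppose that $\trh(\aleph_1,\aleph_0)$ fails, as it does under Chang's conjecture. Then:
\begin{enumerate}[(1)]
\item for every scale on a singular cardinal of countable cofinality, there is a club in its length all of whose points of cofinality $\aleph_3$ are good;
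\item $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_3,\aleph_2)$ fails;
\item there is no inner model of $\zfc$ in which the true $\aleph_3$ is the successor of a singular cardinal of countable cofinality.
\end{enumerate}
\end{mainthm}

We do not prove the bound $\aleph_{\omega_3}$ in $\zfc$ alone. What $\zfc$ proves is the dichotomy of Theorem~\ref{B}.

\subsection{Organization of this paper}
Section~\ref{warm} introduces the guessing principle and records standard facts about the transversal hypothesis.

Section~\ref{guess} contains the combinatorial core. We prove Theorem~\ref{C} and derive from it the lemma used in both applications.

In Section~\ref{pcfsection}, we apply this lemma to pcf generators and prove Theorems \ref{A} and~\ref{B}.

In Section~\ref{scales}, which does not depend on Section~\ref{pcfsection}, we apply it to scales and prove Theorem~\ref{D}.

\subsection{Notation and conventions}\label{notation}
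We write $E^\kappa_\lambda$ for the set of ordinals below $\kappa$ of cofinality $\lambda$, and $\theta^{+n}$ for the $n$-th successor of $\theta$. The image of a set $x$ under a function $e$ is $e[x]$.

The relation $(\kappa_1,\kappa_0)\chang(\mu_1,\mu_0)$ asserts that every structure on $\kappa_1$ in a countable language has an elementary substructure $N$ with $|N|=\mu_1$ and $|N\cap\kappa_0|=\mu_0$. \emph{Chang's conjecture} is the instance $(\aleph_2,\aleph_1)\chang(\aleph_1,\aleph_0)$. A \emph{saturated ideal} on $\lambda$ is a proper $\lambda$-complete ideal $I$ on $\lambda$ that contains all singletons and for which $\mathcal P(\lambda)/I$ has the $\lambda^+$-chain condition.

For a set $a$ of infinite regular cardinals, $\pcf(a)$ is the set of cofinalities of the ultraproducts $\prod a/U$, where $U$ ranges over the ultrafilters on $a$. Thus $\pcf$ is monotone, commutes with finite unions, fixes finite sets, and preserves minima. The set $a$ is \emph{progressive} iff $|a|<\min(a)$. It is an \emph{interval} iff it contains every regular cardinal lying between two of its members.

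For functions $f,g$ from $\omega$ to the ordinals, $f<^*g$ means that $f(n)<g(n)$ for almost all $n$, that is, for all but finitely many. The relation $\le^*$ is defined likewise.

\section{Warming up}\label{warm}
\subsection{Absorbing guesses}
\begin{defn} A \emph{$\theta$-labelling} of an ordinal $\rho$ is a sequence $\vec V=\langle V_\alpha\mid\alpha<\rho\rangle$ of sets whose union has size at most $\theta$. For $x\s\rho$, we write
$$V(x):=\bigcup\{V_\alpha\mid\alpha\in x\}\quad\text{and}\quad\hull_{\vec V}(x):=\{\beta<\rho\mid V_\beta\s V(x)\}.$$
We say that $x$ \emph{absorbs} $\beta$ iff $\beta\in\hull_{\vec V}(x)$.
\end{defn}

Note that $\hull_{\vec V}$ is monotone. As an example, give $\rho$ a topology with a base of size $\theta$, and let $V_\alpha$ be the set of basic neighbourhoods of $\alpha$. Then $\hull_{\vec V}(x)$ is the closure of $x$.

\begin{defn}[Main definition] $\acg(S,\theta)$ asserts the existence of a matrix $\langle A_{\delta,i}\mid\delta\in S,\ i<\lambda\rangle$ such that:
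\begin{enumerate}
\item $A_{\delta,i}\in[\delta]^{<\lambda}$ for all $\delta\in S$ and $i<\lambda$;
\item for every club $D\s\lambda^+$ and every $\theta$-labelling $\vec V$ of $\lambda^+$, there are $\delta\in S$ and $i<\lambda$ such that $A_{\delta,i}\s D$ and $V_\delta\s V(A_{\delta,i})$.
\end{enumerate}
\end{defn}

Up to renaming the labels, this is the conclusion of Theorem~\ref{C}. It is easy to obtain from cardinal arithmetic.

\begin{prop}\label{easy} If $\lambda^\theta=\lambda$, then $\acg(S,\theta)$ holds.
\end{prop}
\begin{proof} Let $\langle A_{\delta,i}\mid i<\lambda\rangle$ enumerate $[\delta]^{\le\theta}$. Given $D$ and $\vec V$, pick $x\in[D]^{\le\theta}$ with $V(x)=V(D)$. Any $\delta\in S\cap D$ above $\sup(x)$ is absorbed by $x$, and $x=A_{\delta,i}$ for some $i<\lambda$.
\end{proof}

This does not help with Theorem~\ref{B}, whose first clause is of interest only when $2^\theta\ge\theta^{+3}$. In that case there are too many small sets to list. A list that is merely cofinal in $[\lambda^+]^{\le\theta}$ secures absorption, but its members may leave the club.

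\subsection{The transversal hypothesis}
The next proposition is well known.

\begin{prop}\label{noth} Each of the following implies that $\trh(\lambda,\theta)$ fails:
\begin{enumerate}[(1)]
\item $\lambda>\theta^+$;
\item $\lambda=\theta^+$ and $(\theta^{++},\theta^+)\chang(\theta^+,\theta)$;
\item there is a saturated ideal on $\lambda$.
\end{enumerate}
\end{prop}
\begin{proof} Suppose that $\langle f_\alpha\mid\alpha<\lambda^+\rangle$ witnesses $\trh(\lambda,\theta)$. For $\alpha<\beta<\lambda^+$, fix $d(\alpha,\beta)<\lambda$ such that $f_\alpha(j)\ne f_\beta(j)$ for all $j\ge d(\alpha,\beta)$. If $N\s\lambda^+$ and the values of $d$ on pairs from $N$ are bounded by some $j<\lambda$, then $\alpha\mapsto f_\alpha(j)$ is injective over $N$, so that $|N|\le\theta$.

(1) As $\lambda$ is regular, $N:=\theta^+$ contradicts this.

(2) A set $N$ that is closed under $d$, with $|N|=\theta^+$ and $|N\cap\theta^+|=\theta$, contradicts this.

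(3) Let $I$ be a saturated ideal on $\lambda$. For each $\alpha<\lambda^+$, pick $t_\alpha<\theta$ with $f_\alpha^{-1}\{t_\alpha\}\notin I$. Some value $t$ is picked $\lambda^+$ many times. The corresponding sets $f_\alpha^{-1}\{t\}$ have pairwise bounded intersections, contradicting the chain condition.
\end{proof}

\section{Guessing at the critical cofinality}\label{guess}
\subsection{Obtaining the guesses}
The proof of Theorem~\ref{C} starts as Shelah's proof of Fact~\ref{classical} does, by collecting counterexamples into a decreasing sequence of clubs (see \cite[\S2]{IR} for an account of this method). In Shelah's proof, the trace of the sequence on a single guess stabilizes, and this is already a contradiction.

Here there is only room for $\lambda$ many steps, and each step brings a new labelling. So we shall not get a contradiction at any one point $\delta$. Instead, at each step we record a label of $\delta$ that failed to be absorbed, and we then compare the records of different points.

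\begin{thm}\label{guessing} Suppose that $\trh(\lambda,\theta)$ fails. For each $\delta\in S$, let $e_\delta:\lambda\rightarrow\delta$ be a surjection. Then there is a club $E\s\lambda^+$ such that $\langle e_\delta[i]\cap E\mid\delta\in S,\ i<\lambda\rangle$ witnesses $\acg(S,\theta)$.
\end{thm}
\begin{proof} Suppose not. Then, for every club $E\s\lambda^+$, there are a club $D^E\s\lambda^+$ and a sequence $\vec V^E$ of subsets of $\theta$ such that, for all $\delta\in S$ and $i<\lambda$,
\begin{equation}\label{counter}
e_\delta[i]\cap E\s D^E\implies V^E_\delta\nsubseteq V^E(e_\delta[i]\cap E).
\end{equation}
Define a $\s$-decreasing sequence $\langle E_j\mid j\le\lambda\rangle$ of clubs in $\lambda^+$ by recursion:
\begin{enumerate}
\item $E_0:=\lambda^+$;
\item $E_{j+1}:=E_j\cap D^{E_j}$;
\item $E_j:=\bigcap_{j'<j}E_{j'}$ for every nonzero limit ordinal $j\le\lambda$.
\end{enumerate}
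Write $\vec V^j$ for $\vec V^{E_j}$. The set $T:=S\cap E_\lambda$ has size $\lambda^+$.

For $\delta\in T$ and $j<\lambda$, let $i(\delta,j)$ be the largest $i\le j$ such that
$$e_\delta[i]\cap E_j\s E_{j+1}.$$
This is well defined, since the set of such $i$ contains $0$ and is closed under suprema. Put
$$x_{\delta,j}:=e_\delta[i(\delta,j)]\cap E_j.$$

\begin{claim}\label{capture} Let $\gamma<\delta$ be elements of $T$. Then $\gamma\in x_{\delta,j}$ for all sufficiently large $j<\lambda$.
\end{claim}
\begin{proof} Fix $i<\lambda$ with $\gamma\in e_\delta[i]$. The sets $E_j\setminus E_{j+1}$, for $j<\lambda$, are pairwise disjoint, so fewer than $\lambda$ many of them meet $e_\delta[i]$. As $\lambda$ is regular, every sufficiently large $j<\lambda$ satisfies $j\ge i$ and $e_\delta[i]\cap E_j\s E_{j+1}$. For such a $j$, we have $i(\delta,j)\ge i$. Since $\gamma\in E_\lambda\s E_j$, it follows that $\gamma\in x_{\delta,j}$.
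\end{proof}

For all $\delta\in T$ and $j<\lambda$, we have $x_{\delta,j}\s E_{j+1}\s D^{E_j}$. So, by \eqref{counter}, we may define $f_\delta:\lambda\rightarrow\theta$ via
$$f_\delta(j):=\min\bigl(V^j_\delta\setminus V^j(x_{\delta,j})\bigr).$$
Let $\gamma<\delta$ be elements of $T$. Whenever $\gamma\in x_{\delta,j}$,
$$f_\gamma(j)\in V^j_\gamma\s V^j(x_{\delta,j}),\quad\text{whereas}\quad f_\delta(j)\notin V^j(x_{\delta,j}).$$
By Claim~\ref{capture}, then, $f_\gamma(j)\ne f_\delta(j)$ for all sufficiently large $j<\lambda$. So $\langle f_\delta\mid\delta\in T\rangle$ gives a witness to $\trh(\lambda,\theta)$, contrary to our hypothesis.
\end{proof}

This proves Theorem~\ref{C}. By Proposition~\ref{noth}, we get:

\begin{cor}\label{guesscor} $\acg(S,\theta)$ holds in $\zfc$ whenever $\lambda>\theta^+$. It holds for $\lambda=\theta^+$ if $(\theta^{++},\theta^+)\chang(\theta^+,\theta)$, or if there is a saturated ideal on $\theta^+$.\qed
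\end{cor}

\begin{remark}\label{limit} Chang's conjecture does not yield the analogous guessing for clubs in $\omega_1$. Martin's Maximum implies Chang's conjecture \cite{FMS}. It also implies that, given $\aleph_1$ many infinite subsets of $\omega_1$, some club includes none of them \cite{Ba}. Finally, if $\omega_1$ is labelled by pairwise almost disjoint infinite subsets of $\omega$, then a finite set absorbs only its own elements.
\end{remark}

\subsection{Moving to longer sequences}
We now transfer the guesses to a labelling of a longer ordinal. The construction below, of a continuous sequence that outruns all guesses, is taken from Shelah's proof of Fact~\ref{four}.

\begin{lemma}\label{reflect} Suppose that $\acg(S,\theta)$ holds. Let $\rho$ be an ordinal of cofinality greater than $\lambda^+$, and let $\mathcal V$ be a family of at most $\lambda^+$ many $\theta$-labellings of $\rho$.

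Then there is a $\delta<\rho$ of cofinality $\lambda^+$ such that, for every $\vec V\in\mathcal V$ and every club $C$ in $\delta$, the set $\hull_{\vec V}(C)$ is cofinal in $\rho$.
\end{lemma}
\begin{proof} Let $\langle A_{\gamma,i}\mid\gamma\in S,\ i<\lambda\rangle$ witness $\acg(S,\theta)$. We define a strictly increasing and continuous map $\pi:\lambda^+\rightarrow\rho$ by recursion, starting with $\pi(0):=0$ and taking suprema at limit stages. Suppose that $\pi$ has been defined up to and including $\xi$. The family
$$\mathcal H_\xi:=\{\hull_{\vec V}(\pi[A_{\gamma,i}])\mid\vec V\in\mathcal V,\ \gamma\in S,\ i<\lambda,\ A_{\gamma,i}\s\xi\}$$
has size at most $\lambda^+<\cf(\rho)$. So we may pick $\pi(\xi+1)<\rho$ above $\pi(\xi)$ such that every member of $\mathcal H_\xi$ that is bounded in $\rho$ is a subset of $\pi(\xi+1)$.

Put $\delta:=\sup(\pi[\lambda^+])$, so that $\delta<\rho$ and $\cf(\delta)=\lambda^+$. Let $\vec V\in\mathcal V$ and let $C$ be a club in $\delta$. Apply the guessing to the club $\pi^{-1}[C]$ and the labelling $\langle V_{\pi(\xi)}\mid\xi<\lambda^+\rangle$. We obtain $\gamma\in S$ and $i<\lambda$ such that $A:=A_{\gamma,i}$ satisfies
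$$\pi[A]\s C\quad\text{and}\quad\pi(\gamma)\in\hull_{\vec V}(\pi[A]).$$
As $|A|<\lambda=\cf(\gamma)$, there is a $\xi<\gamma$ with $A\s\xi$. Thus $\hull_{\vec V}(\pi[A])$ belongs to $\mathcal H_\xi$. It contains $\pi(\gamma)$, so it is not a subset of $\pi(\xi+1)$. It is therefore cofinal in $\rho$, and so is its superset $\hull_{\vec V}(C)$.
\end{proof}

\section{Bounding pcf}\label{pcfsection}
\subsection{Preliminaries}
We shall use the following theorems of Shelah \cite{Sh}. Proofs of all of them may be found in \cite{AM}.

\begin{fact}\label{pcffacts} Let $a$ be a nonempty progressive set of regular cardinals.
\begin{enumerate}[(1)]
\item $\pcf(a)$ has a maximum.
\item If $z\s\pcf(a)$ and $|z|<\min(a)$, then $\pcf(z)\s\pcf(a)$.
\item If $a$ is an interval, then so is $\pcf(a)$.
\item Suppose that $\mu$ is a singular cardinal, $\kappa<\mu$ is an infinite cardinal, $a$ is the set of all regular cardinals in $(\kappa,\mu)$, and $|a|\le\kappa$. Then $\cf([\mu]^\kappa,{\s})=\max\pcf(a)$.
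\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem~2.23]{AM}}]\label{representation} For every singular cardinal $\mu$ of uncountable cofinality, there is a club $c\s\mu$ consisting of cardinals such that $\prod_{\nu\in c}\nu^+$ has true cofinality $\mu^+$ modulo the ideal of bounded sets.
\end{fact}

\begin{fact}[Transitive generators, {\cite[Theorem~6.9]{AM}}]\label{generators} Suppose that $b$ is an infinite set of regular cardinals with $|b|^+<\min(b)$. Then there is a sequence $\langle B_\tau\mid\tau\in b\rangle$ of subsets of $b$ such that, for every $\tau\in b$:
\begin{enumerate}
\item $\max\pcf(B_\tau)=\tau$;
\item $B_\tau$ belongs to every ultrafilter $U$ on $b$ for which $\cf(\prod b/U)=\tau$;
\item $B_\sigma\s B_\tau$ for every $\sigma\in B_\tau$.
\end{enumerate}
\end{fact}

\subsection{The bound}
The next theorem covers both clauses of Theorem~\ref{B}. For the first clause, the sets $a_n$ will be singletons.

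\begin{thm}\label{bound} Suppose that $\acg(S,\theta)$ holds. Let $a$ be an infinite interval of regular cardinals such that:
\begin{enumerate}
\item $\min(a)$ is a successor cardinal greater than $\lambda^{+3}$;
\item $|a|\le\lambda^+$ and $\cf([a]^{\le\theta},{\s})\le\lambda^+$;
\item $a=\bigcup_{n<\theta}a_n$, where $\pcf(a_n)\s a$ for every $n<\theta$.
\end{enumerate}
Then $|\pcf(a)|\le\lambda^+$.
\end{thm}
\begin{proof} Suppose not. Write $\min(a)=\aleph_{\epsilon+1}$ and $\rho:=\lambda^{++}$. For $\alpha<\rho$, let $\tau_\alpha:=\aleph_{\epsilon+\alpha+1}$, and put $b:=\{\tau_\alpha\mid\alpha<\rho\}$. For every nonzero limit ordinal $\alpha<\rho$, the cardinal $\aleph_{\epsilon+\alpha}$ has cofinality at most $\lambda^+$, and so it is singular. Thus $b$ is an interval of regular cardinals, of ordertype $\rho$. By Fact~\ref{pcffacts}(3), the sets $a$, $b$ and $\pcf(a)$ are intervals with the same minimum. Since $|a|<\rho\le|\pcf(a)|$,
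$$a\s b\s\pcf(a).$$

As $|b|^+=\lambda^{+3}<\min(b)$, we may fix a sequence $\langle B_\tau\mid\tau\in b\rangle$ as in Fact~\ref{generators}. For $z\s b$, write $B(z):=\bigcup_{\tau\in z}B_\tau$.

\begin{claim}\label{large} For every $\beta<\rho$, $\tau_\beta\in\pcf(B_{\tau_\beta}\cap a)$.
\end{claim}
\begin{proof} Since $\tau_\beta\in\pcf(a)$, there is an ultrafilter $U$ on $b$ with $a\in U$ and $\cf(\prod b/U)=\tau_\beta$. By Fact~\ref{generators}(ii), $B_{\tau_\beta}\cap a\in U$.
\end{proof}

\begin{claim}\label{club} For every $\delta<\rho$ of uncountable cofinality, there is a club $C$ in $\delta$ such that $B_{\tau_\alpha}\s B_{\tau_\delta}$ for all $\alpha\in C$.
\end{claim}
\begin{proof} By Fact~\ref{representation} for $\mu:=\aleph_{\epsilon+\delta}$, there is a club $C'$ in $\delta$ such that $\prod_{\alpha\in C'}\tau_\alpha$ has true cofinality $\tau_\delta$ modulo the bounded sets. Let
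$$x:=\{\tau_\alpha\mid\alpha\in C'\}\setminus B_{\tau_\delta}.$$
If $x$ is cofinal in $\mu$, then an ultrafilter $U$ on $b$ that contains all nonempty final segments of $x$ satisfies $\cf(\prod b/U)=\tau_\delta$ and $B_{\tau_\delta}\notin U$. This contradicts Fact~\ref{generators}(ii). So $\tau_\alpha\in B_{\tau_\delta}$ for all $\alpha$ in a final segment $C$ of $C'$. By Fact~\ref{generators}(iii), this $C$ works.
\end{proof}

\begin{claim}\label{compact} If $x\s b$ and $\pcf(x)\s b$, then $x\s B(w)$ for some finite $w\s\pcf(x)$.
\end{claim}
\begin{proof} Otherwise, there is an ultrafilter $U$ on $b$ that contains $x$ and contains no $B_\tau$ with $\tau\in\pcf(x)$. But $\cf(\prod b/U)\in\pcf(x)$, contradicting Fact~\ref{generators}(ii).
\end{proof}

\begin{claim}\label{cover} For every $\delta<\rho$, there is a sequence $\langle z_n\mid n<\theta\rangle$ of finite subsets of $a$ such that:
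\begin{itemize}
\item $B_{\tau_\delta}\cap a_n\s B(z_n)$ for every $n<\theta$;
\item every element of $\pcf(\bigcup_{n<\theta}B(z_n))$ is at most $\tau_\delta$.
\end{itemize}
\end{claim}
\begin{proof} For each $n<\theta$, we have $\pcf(B_{\tau_\delta}\cap a_n)\s a\cap\pcf(B_{\tau_\delta})$. So Claim~\ref{compact} provides a finite $z_n\s a\cap\pcf(B_{\tau_\delta})$ with $B_{\tau_\delta}\cap a_n\s B(z_n)$.

Put $z:=\bigcup_{n<\theta}z_n$. By Fact~\ref{pcffacts}(2), $\pcf(z)\s\pcf(B_{\tau_\delta})$. By Fact~\ref{generators}(i), and since $b$ is an interval, the latter set is included in $\{\tau_\alpha\mid\alpha\le\delta\}$. Using Claim~\ref{compact} again, fix a finite $w\s\{\tau_\alpha\mid\alpha\le\delta\}$ with $z\s B(w)$. By Fact~\ref{generators}(iii), $B(z)\s B(w)$. As $w$ is finite,
$$\pcf(B(z))\s\bigcup\nolimits_{\tau\in w}\pcf(B_\tau),$$
and every element of this union is at most $\tau_\delta$.
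\end{proof}

Fix a cofinal family $\mathcal N\s[a]^{\le\theta}$ of size at most $\lambda^+$. For each $N\in\mathcal N$, define a $\theta$-labelling $\vec V^N$ of $\rho$ via
$$V^N_\alpha:=\{(n,z)\in\theta\times[N]^{<\omega}\mid B_{\tau_\alpha}\cap a_n\nsubseteq B(z)\}.$$
Let $\delta<\rho$ be given by Lemma~\ref{reflect} for the family $\{\vec V^N\mid N\in\mathcal N\}$. For this $\delta$, let $C$ be given by Claim~\ref{club}, and let $\langle z_n\mid n<\theta\rangle$ be given by Claim~\ref{cover}. Pick an $N\in\mathcal N$ that includes $\bigcup_{n<\theta}z_n$.

For all $\alpha\in C$ and $n<\theta$,
$$B_{\tau_\alpha}\cap a_n\s B_{\tau_\delta}\cap a_n\s B(z_n).$$
Hence none of the pairs $(n,z_n)$ belongs to $V^N(C)$. By the choice of $\delta$, there is a $\beta\in\hull_{\vec V^N}(C)$ above $\delta$. Then none of the pairs $(n,z_n)$ belongs to $V^N_\beta$, which means that $B_{\tau_\beta}\cap a_n\s B(z_n)$ for all $n<\theta$. Therefore
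$$B_{\tau_\beta}\cap a\s\bigcup\nolimits_{n<\theta}B(z_n).$$
By Claims \ref{large} and \ref{cover}, $\tau_\beta\le\tau_\delta$. This contradicts the fact that $\beta>\delta$.
\end{proof}

\begin{remark} By Corollary~\ref{guesscor}, the guessing hypothesis holds in $\zfc$ for $\lambda=\theta^{++}$. This instance recovers Shelah's bound $|\pcf(a)|\le|a|^{+3}$. The new case is $\lambda=\theta^+$.
\end{remark}

\subsection{Applications}
\begin{proof}[Proof of Theorem~\ref{B}] Suppose that $\trh(\theta^+,\theta)$ fails. Let $\lambda:=\theta^+$ and $S:=E^{\lambda^+}_\lambda$. By Theorem~\ref{guessing}, $\acg(S,\theta)$ holds.

(1) Let $a$ be a progressive interval of size $\theta$, so that $\min(a)>\theta$. Deleting a finite initial segment of $a$ changes $\pcf(a)$ by a finite set. We may thus assume that $\min(a)$ is a successor cardinal above $\theta^{+4}=\lambda^{+3}$. Now apply Theorem~\ref{bound}, letting $\langle a_n\mid n<\theta\rangle$ enumerate the singletons of $a$.

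(2) Write $\mu:=\aleph_\delta$ and $\kappa:=\theta^{+4}$. As $\mu$ is a limit cardinal above $\theta$, we have $\kappa<\mu$. Let $a$ be the set of regular cardinals in $(\kappa,\mu)$. Then $\min(a)=\lambda^{+4}$ and $|a|\le|\delta|\le\theta^{++}$. Since $\cf([\theta^{++}]^{\le\theta},{\s})=\theta^{++}$, Clauses (i) and (ii) of Theorem~\ref{bound} are satisfied.

Let $\langle\mu_n\mid n<\theta\rangle$ be a sequence of infinite cardinals that is cofinal in $\mu$, and put $a_n:=a\cap\mu_n$. Every element of $\pcf(a_n)$ is a regular cardinal greater than $\kappa$ and at most $|\prod a_n|\le2^{\mu_n}<\mu$. So Clause~(iii) is satisfied as well, and we infer that $|\pcf(a)|\le\theta^{++}$.

It follows that $\max\pcf(a)<\aleph_{\theta^{+3}}$, for otherwise the interval $\pcf(a)$ would contain $\aleph_{\alpha+1}$ whenever $\delta\le\alpha<\theta^{+3}$. Finally, since $\mu$ is a strong limit of cofinality $\theta$, Fact~\ref{pcffacts}(4) gives
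\[2^\mu=\mu^\theta\le\mu^\kappa=2^\kappa\cdot\cf([\mu]^\kappa,{\s})=\max\pcf(a)<\aleph_{\theta^{+3}}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}] By Proposition~\ref{noth}, $\trh(\aleph_1,\aleph_0)$ fails. So Clause~(2) is the case $\theta=\aleph_0$ of Theorem~\ref{B}(2).

For Clause~(1), let $a:=\{\aleph_n\mid 0<n<\omega\}$. By Theorem~\ref{B}(1) and Fact~\ref{pcffacts}(3), $\pcf(a)$ is an interval of size at most $\aleph_2$ that starts at $\aleph_1$. So, by Fact~\ref{pcffacts}(4),
$$\cf([\aleph_\omega]^{\aleph_0},{\s})=\max\pcf(a)<\aleph_{\omega_3}.$$
If $\aleph_\omega$ is a strong limit, then $2^{\aleph_\omega}=\aleph_\omega^{\aleph_0}=2^{\aleph_0}\cdot\cf([\aleph_\omega]^{\aleph_0},{\s})<\aleph_{\omega_3}$.
\end{proof}

The comparison with Fact~\ref{magidor}(2) raises the following question. By Remark~\ref{limit}, it cannot be settled by repeating our argument one cardinal lower.

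\begin{question} Does Chang's conjecture imply that $\cf([\aleph_\omega]^{\aleph_0},{\s})<\aleph_{\omega_2}$?
\end{question}

\section{Good points}\label{scales}
In this section, $\vec f=\langle f_\alpha\mid\alpha<\rho\rangle$ denotes a $<^*$-increasing sequence of functions from $\omega$ to the ordinals, where $\cf(\rho)>\omega$.

A function $g$ is an \emph{exact upper bound} of $\vec f$ iff $f_\alpha<^*g$ for all $\alpha<\rho$, and every $h<^*g$ satisfies $h<^*f_\alpha$ for some $\alpha<\rho$. We say that $\vec f$ is \emph{good} iff it has an exact upper bound $g$ with $\cf(g(n))=\cf(\rho)$ for all $n<\omega$.

A \emph{scale} on a singular cardinal $\mu$ of countable cofinality is a $<^*$-increasing and $<^*$-cofinal sequence, of regular length, in a product $\prod_{n<\omega}\mu_n$ of regular cardinals increasing to $\mu$. By a theorem of Shelah \cite[Chapter~II]{Sh}, every such $\mu$ carries a scale of length $\mu^+$. An ordinal $\rho$ is a \emph{good point} of a scale iff the restriction of the scale to $\rho$ is good.

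\begin{fact}[Shelah; see {\cite[Theorem~2.15]{AM}}]\label{bpp} Suppose that $\cf(\rho)>\omega_1$. Suppose also that for every sequence $\langle Y_n\mid n<\omega\rangle$ of countable sets of ordinals such that $n\mapsto\sup(Y_n)$ is a $<^*$-upper bound of $\vec f$, there is a $\beta<\rho$ such that the map
$$n\mapsto\min(Y_n\setminus f_\beta(n)),$$
which is defined for almost all $n$, is again a $<^*$-upper bound of $\vec f$.

Then $\vec f$ has an exact upper bound $g$ with $\cf(g(n))>\omega$ for all $n<\omega$.
\end{fact}

The following condition is a form of Shelah's notion of obedience.

\begin{defn} We say that $\vec f$ is \emph{club-bounded} iff for every $\delta<\rho$ of cofinality $\omega_2$, there are a club $C$ in $\delta$ and a $\beta<\rho$ such that $\sup_{\alpha\in C}f_\alpha\le^*f_\beta$, where the supremum is taken pointwise.
\end{defn}

\begin{thm}\label{good} Suppose that $\trh(\aleph_1,\aleph_0)$ fails. If $\vec f$ is club-bounded and $\cf(\rho)=\omega_3$, then $\vec f$ is good.
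\end{thm}
\begin{proof} By Theorem~\ref{guessing}, $\acg(E^{\omega_2}_{\omega_1},\omega)$ holds.

\begin{claim} $\vec f$ has an exact upper bound $g$ with $\cf(g(n))>\omega$ for all $n<\omega$.
\end{claim}
\begin{proof} Let $\langle Y_n\mid n<\omega\rangle$ be as in Fact~\ref{bpp}. Define an $\omega$-labelling of $\rho$ via
$$V_\alpha:=\{(n,y)\mid n<\omega,\ y\in Y_n,\ y<f_\alpha(n)\}.$$
Let $\delta<\rho$ be the ordinal of cofinality $\omega_2$ given by Lemma~\ref{reflect} for $\{\vec V\}$. Fix a club $C$ in $\delta$ and a $\beta<\rho$ with $\sup_{\alpha\in C}f_\alpha\le^*f_\beta$.

For almost all $n$, the ordinal $h(n):=\min(Y_n\setminus f_\beta(n))$ is defined and is at least $\sup_{\alpha\in C}f_\alpha(n)$, so that $(n,h(n))\notin V(C)$. Hence $f_\gamma\le^*h$ for every $\gamma\in\hull_{\vec V}(C)$. This hull is cofinal in $\rho$, so $h$ is a $<^*$-upper bound of $\vec f$. The claim now follows from Fact~\ref{bpp}.
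\end{proof}

Let $g$ be as in the claim. It remains to verify that $\cf(g(n))=\omega_3$ for almost all $n$, since finitely many values of $g$ may be changed freely. This part is standard.

$\br$ Let $I:=\{n<\omega\mid\cf(g(n))>\omega_3\}$. Fix a cofinal $X\s\rho$ of size $\aleph_3$. For $n\in I$, put
$$h(n):=\sup\{f_\alpha(n)\mid\alpha\in X,\ f_\alpha(n)<g(n)\},$$
and put $h(n):=0$ for $n\notin I$. Then $h$ is pointwise below $g$, so $h<^*f_\alpha<^*g$ for some $\alpha\in X$. But $f_\alpha(n)\le h(n)$ for almost all $n\in I$. So $I$ is finite.

$\br$ Let $\chi\in\{\omega_1,\omega_2\}$ and $I:=\{n<\omega\mid\cf(g(n))=\chi\}$. For $n\in I$, let $\langle g_j(n)\mid j<\chi\rangle$ be increasing and cofinal in $g(n)$. For $n\notin I$, put $g_j(n):=0$. As $\chi<\cf(\rho)$, there is a single $\alpha<\rho$ with $g_j<^*f_\alpha$ for all $j<\chi$. As $\chi$ is uncountable and $f_\alpha<^*g$, there is a $j<\chi$ with $f_\alpha(n)<g_j(n)$ for almost all $n\in I$. So $I$ is finite.
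\end{proof}

To derive the last two clauses of Theorem~\ref{D}, we follow the usual route from good points to such conclusions (see \cite{Cu,FM}). It goes through the following well-known lemma.

\begin{lemma}\label{values} If $\vec f$ is good and $X$ is cofinal in $\rho$, then there is an $n<\omega$ such that $|\{f_\alpha(n)\mid\alpha\in X\}|\ge\cf(\rho)$.
\end{lemma}
\begin{proof} Write $\chi:=\cf(\rho)$, and let $g$ witness that $\vec f$ is good. For each $n<\omega$, let $\langle g_j(n)\mid j<\chi\rangle$ be increasing and cofinal in $g(n)$. Every $g_j$ is $<^*$-below some $f_\alpha$ with $\alpha\in X$, and every $f_\alpha$ is $<^*$-below some $g_j$. So we may choose an increasing sequence $\langle j_k\mid k<\chi\rangle$ in $\chi$ and ordinals $\alpha_k\in X$ such that
$$g_{j_k}<^*f_{\alpha_k}<^*g_{j_{k+1}}.$$
There is an $n<\omega$ at which both inequalities hold for $\chi$ many $k$. For these $k$, the values $f_{\alpha_k}(n)$ are pairwise distinct.
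\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}] (1) Let $\langle f_\alpha\mid\alpha<\kappa\rangle$ be a scale in $\prod_{n<\omega}\mu_n$. For each $\delta\in E^\kappa_{\omega_2}$, fix a club $C_\delta$ in $\delta$ of ordertype $\omega_2$. Then $\sup_{\alpha\in C_\delta}f_\alpha(n)<\mu_n$ whenever $\mu_n>\omega_2$. So there is a $\beta_\delta<\kappa$ with $\sup_{\alpha\in C_\delta}f_\alpha\le^*f_{\beta_\delta}$.

Let $D$ be the club of ordinals below $\kappa$ that are closed under $\delta\mapsto\beta_\delta$. For every $\rho\in D$ of cofinality $\omega_3$, the restriction of the scale to $\rho$ is club-bounded. By Theorem~\ref{good}, it is good.

(2) Fix a scale $\langle f_\alpha\mid\alpha<\aleph_{\omega+1}\rangle$ on $\aleph_\omega$, and let $D$ be as in Clause~(1). For each $\beta<\aleph_{\omega+1}$, fix an injection $u_\beta:\beta\rightarrow\aleph_\omega$. Suppose that $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_3,\aleph_2)$. Then there is an $N\s\aleph_{\omega+1}$, with $|N|=\aleph_3$ and $|N\cap\aleph_\omega|=\aleph_2$, that is closed under the maps
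$$(\alpha,\beta)\mapsto u_\beta(\alpha),\qquad\alpha\mapsto\min(D\setminus(\alpha+1)),\qquad\alpha\mapsto f_\alpha(n)\quad(n<\omega).$$
By closure under the first map, $|N\cap\beta|\le\aleph_2$ for all $\beta\in N$, so $N$ has ordertype $\omega_3$. By closure under the second, $\sup(N)\in D$, and hence $\sup(N)$ is a good point. By Lemma~\ref{values} and closure under the remaining maps, $|N\cap\aleph_\omega|\ge\aleph_3$. This is a contradiction.

(3) Suppose that $W$ is an inner model of $\zfc$ in which $\mu$ is a singular cardinal of countable cofinality, and that $(\mu^+)^W=\omega_3$. Let $\vec f=\langle f_\alpha\mid\alpha<\omega_3\rangle$ be, in $W$, a scale on $\mu$. In $W$, every nonzero limit ordinal $\delta<\omega_3$ has a club of ordertype less than $\mu$. As in Clause~(1), the pointwise supremum of $\vec f$ over this club is $\le^*$-below some $f_\beta$. This is upward absolute, so $\vec f$ is club-bounded in $V$.

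By Theorem~\ref{good}, $\vec f$ is good. By Lemma~\ref{values}, there are $\aleph_3$ many ordinals below $\mu$, contradicting the fact that $\mu<\omega_3$.
\end{proof}

\end{document}
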